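\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\lk}{\mathfrak{k}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\pr}{pr}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[lem]{Remark}

\begin{document}
\title{Stokes Matrices and Kac--Moody Poisson Lie Groups}
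\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Our aim is to carry into infinite dimensions the link, found by Boalch \cite{B1}, between irregular connections and dual Poisson Lie groups. For $\g=\mathfrak{gl}_n(\IC)$ and a regular diagonal matrix $A$, he showed that the Stokes data at $z=0$ of
\begin{equation}\label{conn}
\nabla=d-\cA\,dz,\qquad \cA=\frac{A}{z^2}+\frac{B}{z},
\end{equation}
depend on $B\in\g\cong\g^*$ through a holomorphic Poisson map to the dual group $G^*$.

Here $\g$ will be an arbitrary symmetrisable Kac--Moody algebra, with Cartan subalgebra $\h$ and simple roots $\al_i$. The residue $B$ will range over the space $\g^\infty$ of sums $\sum B_\al$ whose root components decrease rapidly. In the affine case these are the smooth loops, at any complex level. The dual group $G^*$ is built from the two pro-unipotent groups of $\g$. (Both spaces are described in Section \ref{sn: PL}.) We will prove:

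\begin{thm}\label{thm: main}
Let $\g$ be a symmetrisable Kac--Moody algebra and choose $A\in\h$ with $\im\al_i(A)>0$ for all $i$. Then \eqref{conn} has Stokes data for every $B\in\g^\infty$, and they define a holomorphic map
$$\nu:\g^\infty\longrightarrow G^*.$$
This map is Poisson for the linear Poisson structure on $\g^\infty$ and $2\pi i$ times the standard Poisson Lie structure on $G^*$.
\end{thm}

The proof also covers reductive Lie algebras, so the main theorem of \cite{B1} is a special case (Remark \ref{rmk: finite}).

That theorem has been extended to all complex reductive groups \cite{B3} and to poles of higher order \cite{B2}. It has been quantised by Toledano Laredo and Xu \cite{TX} and, for higher order poles, by Xu \cite{X}. In all of these works $\g$ is finite-dimensional, as it is in the general linearisation theorem of Alekseev and Meinrenken \cite{AM}. The results closest to Theorem \ref{thm: main} that we know are those of Bridgeland and Toledano Laredo \cite{BT}, who compute the Taylor series of the Stokes map for affine algebraic groups, and of Appel and Toledano Laredo \cite{AT}, who study the dynamical KZ equations of a Kac--Moody algebra over formal power series in $\hbar$. These make it natural to expect a formal version of Theorem \ref{thm: main}.

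The main point here is that $\nu$ exists globally, with no smallness or analyticity assumption on $B$. We have no Lie group in which to solve \eqref{conn}, since $\ad B$ is unbounded and generally cannot be exponentiated. However $\ad B$ loses only one power of the height, and after a Borel transform the resolvent of $\ad A$ gains one back. This will show that the Taylor series of $\nu$ has infinite radius of convergence.

As an application we obtain a Ginzburg--Weinstein theorem for loop groups. Let $L\lk$ be the space of smooth loops of skew-Hermitian $n\times n$ matrices. The dual $LK^*$ of the loop group of $U(n)$ consists of the smooth loops $b:S^1\to GL_n(\IC)$ that extend holomorphically and invertibly to the unit disc, with $b(0)$ upper triangular with positive diagonal.

\begin{thm}\label{thm: GW}
For the affine algebra $\wh{\mathfrak{gl}}_n$ and $A$ as in Section \ref{sn: GW}, the map $\nu$ restricts to a Poisson diffeomorphism of Fr\'echet manifolds $L\lk\cong LK^*$, the standard Poisson structure on $LK^*$ being scaled by $\pi$.
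\end{thm}

On constant loops this is the isomorphism $\lk^*\cong K^*$ of Ginzburg and Weinstein \cite{GW}, in the form given in \cite{B1}. The proofs in those papers use compactness of the symplectic leaves, which fails for loops, so we will construct the inverse map directly. We make no claim of bijectivity at non-zero level or in indefinite type.

Section \ref{sn: PL} sets up the two Poisson structures and Section \ref{sn: monod} constructs $\nu$. Theorems \ref{thm: main} and \ref{thm: GW} are then proved in Sections \ref{sn: poisson} and \ref{sn: GW}.

\section{Poisson Lie Groups}\label{sn: PL}

{\bf Kac--Moody Algebras.}\ \ Only the following properties of $\g$ will be needed.

(A1) $\g=\bigoplus\g_\al$ is a sum of finite-dimensional weight spaces for an abelian subalgebra $\h=\g_0$. There are linearly independent $\al_i\in\h^*$ such that each root is an integer combination of the $\al_i$ with coefficients all of one sign.

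(A2) $\g$ has a non-degenerate invariant symmetric form $(\ ,\ )$, and the $\g_\al$ have norms for which the form identifies $\g_{-\al}$ isometrically with the dual of $\g_\al$.

(A3) Put $\br\al=1+|\operatorname{ht}\al|$. There is a constant $C$ such that
$$\|[x,y]\|\le C\br\al\br\be\|x\|\|y\|\qquad(x\in\g_\al,\ y\in\g_\be).$$

These are immediate for reductive Lie algebras and for $\wh{\mathfrak{gl}}_n$. For Kac--Moody algebras, estimates of the type (A3) are due to Kac and Peterson \cite{KP}. We recall the argument.

\begin{lem}
Every symmetrisable Kac--Moody algebra satisfies {\rm(A1)--(A3)}.
\end{lem}
\begin{proof}
Let $\omega_0$ be the compact involution. The Hermitian form $-(\omega_0x,y)$ is positive definite on each root space \cite[Theorem 11.7]{K}, which gives (A2). For $\al>0$ and $y\in\g_{-\al}$, \cite[Lemma 11.6]{K} gives
$$\sum_{\ga>0,\ \al-\ga>0}\ \sum_j\|[e_\ga^j,y]\|^2=\bigl(2(\rho,\al)-(\al,\al)\bigr)\|y\|^2,$$
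where $e^j_\ga$ is any orthonormal basis of $\g_\ga$. The right side is at most $C^2\br\al^2\|y\|^2$. So the alternating form $([x,y],w)$ has norm at most $C\br\al$ on $\g_\ga\times\g_{-\al}\times\g_{\al-\ga}$. Up to permutations and $\omega_0$, this covers all triples of roots with sum zero. If one argument lies in $\h$ the same bound is clear. Now (A3) follows by duality.
\end{proof}

{\bf The Linear Poisson Structure.}\ \ For $s\ge0$ let $E_s$ be the completion of $\g$ in the norm $\|x\|_s=\sum\br\al^s\|x_\al\|$, and put $\g^\infty=\bigcap E_s$. The form is continuous on $E_0$ and the bracket is continuous $E_{s+1}\times E_{s+1}\to E_s$. We write $\delta$ for the projection onto $\h$.

A map on $E_s$ will be called {\em entire} if it is holomorphic and bounded on bounded sets. Equivalently, the symmetric $k$-linear forms $f_k$ in its Taylor series satisfy $\|f_k\|^{1/k}\to0$. An entire function has {\em weight} $\be$ if $f_k$ vanishes on $\g_{\ga_1}\times\dots\times\g_{\ga_k}$ unless $\sum\ga_j=\be$. Define its gradient by $df_B=(\nabla f(B),\,\cdot\,)$.

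\begin{lem}\label{lem: grad}
If $f$ is entire on $E_s$ of weight $\be$, then $\nabla f$ is an entire map $E_{2s+t}\to E_t$ for every $t\ge0$.
\end{lem}
\begin{proof}
For a unit vector $x\in\g_\al$,
$$|f_k(x,B,\dots,B)|\le\|f_k\|\br\al^s\sum_{\ga_2+\dots+\ga_k=\be-\al}\ \prod_j\br{\ga_j}^s\|B_{\ga_j}\|.$$
In each term $\br\al\le\br\be\prod\br{\ga_j}$. Multiplying by $\br\al^t$ and summing over $\al$ gives
$\|\nabla f_k(B)\|_t\le k\|f_k\|\br\be^{s+t}\|B\|_{2s+t}^{k-1}$.
\end{proof}

Finite sums of such functions, with $s$ and $\be$ arbitrary, therefore form a Poisson algebra of functions on $\g^\infty$ under
$$\{f,f'\}(B)=\bigl(B,[\nabla f(B),\nabla f'(B)]\bigr).$$
If $f,f'$ are entire on $E_1$ then their bracket is entire on $E_3$.

{\bf The Group $G^*$.}\ \ Let $N_\pm$ be the pro-unipotent groups with Lie algebras $\wh{\mathfrak n}_\pm=\prod_{\pm\al>0}\g_\al$. Define
$$G^*=\{(b_-,b_+,\Lambda)\ |\ \Lambda\in\h,\ \ b_\pm=n_\pm e^{\pm\pi i\Lambda},\ \ n_\pm\in N_\pm\},$$
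where $b_\pm$ is taken in $N_\pm\rtimes\h$. A {\em regular function} on $G^*$ is a polynomial in finitely many coordinates of $\log n_\pm$ whose coefficients are entire functions of $\Lambda$.

We record a tangent vector by $Z_\pm=b_\pm^{-1}\dot b_\pm\in\h\oplus\wh{\mathfrak n}_\pm$. Thus $\delta Z_-+\delta Z_+=0$, and $Z_+-Z_-$ is an arbitrary element of $\prod\g_\al$. A regular function $f$ involves finitely many coordinates, so $df=(Df,Z_+-Z_-)$ with $Df\in\g$.

For $p\in G^*$ and $X\in\g$, the {\em dressing action} $\sigma_p(X)=(Z_-,Z_+)$ is the unique tangent vector with
\begin{equation}\label{dress}
\Ad(b_+)(X-Z_+)=\Ad(b_-)(X-Z_-).
\end{equation}
Indeed \eqref{dress} prescribes the difference of the two elements $\Ad(b_\pm)Z_\pm$. These lie in $\h\oplus\wh{\mathfrak n}_\pm$ and have opposite $\h$-components, so their difference determines them. Each component of $Z_\pm$ is a regular function of $p$. The standard Poisson bracket on $G^*$ is
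\begin{equation}\label{bracket}
\{f,f'\}(p)=(Z_+-Z_-,Df'),\qquad (Z_-,Z_+)=\sigma_p(Df),
\end{equation}
which is the formula of \cite[Section 2]{B1}.

We can now say precisely what Theorem \ref{thm: main} asserts. For every regular $f$, the function $f\circ\nu$ is a finite sum of entire functions on $E_1$ having weights, and
\begin{equation}\label{goal}
\{f\circ\nu,f'\circ\nu\}=2\pi i\,\{f,f'\}\circ\nu\qquad\text{on }\g^\infty.
\end{equation}

\section{The Monodromy Map}\label{sn: monod}

Fix $A$, and choose $\ep>0$ with $2\ep<\arg\al_i(A)<\pi-2\ep$ for all $i$. The same inequalities then hold for all positive roots, and $|\al(A)|\ge c\br\al$ for all roots, with $c>0$. Put
$$\Sigma_0=\{|\arg z|<\pi/2+\ep\},\qquad\Sigma_1=-\Sigma_0 .$$
We use the principal values of $\log z$ on $\Sigma_0$ and of $\log(-z)$ on $\Sigma_1$, so that $\log z-\log(-z)=\pm\pi i$ on $\pm i\IR_+$. Throughout, $\Lambda=\delta(B)$ and $\cA^0=A/z^2+\Lambda/z$. Gauge transformations act by $F[\cA]=\Ad(F)\cA+F'F^{-1}$.

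{\bf Infinitesimal Residues.}\ \ Let $R$ be a finite-dimensional commutative local $\IC$-algebra with maximal ideal $\m$. We call $B\in\g\otimes\m$ an {\em infinitesimal point}. An entire function has a value at such a point, given by its Taylor series. Two entire functions that agree at all infinitesimal points are equal: take $R=\IC[t]/t^N$ and $B=tB_0$, and use the density of $\g$.

Any finite subset of $\g\otimes\m$ lies in a finite-dimensional nilpotent subalgebra stable under $\h$. So we have a group $\Gamma=\exp(\g\otimes\m)$ on which $\h$ acts, and all computations in $\Gamma\rtimes\h$ below are finite-dimensional.

\begin{lem}\label{lem: inf}
For $B\in\g\otimes\m$ and $j=0,1$ there is a unique holomorphic map $F_j:\Sigma_j\to\Gamma$ such that $F_j[\cA^0]=\cA$ and $\log F_j=O(z)$ as $z\to0$ in closed subsectors.
\end{lem}
\begin{proof}
We treat $j=0$. Suppose that $\log F=O(z)$ and $F^{-1}[\cA]=\cA^0+e(z)/z$ with $e\in\g\otimes\m^k$. For $k=1$ we can take $F=1$. Cauchy's estimates give
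$$e=[A,\log F]/z+B-\Lambda+O(z),$$
so $e=O(1)$ and $\delta e=O(z)$. Replacing $F$ by $F\exp\eta$ raises $k$ by one, provided that $\eta\in\g\otimes\m^k$ solves $\eta'=[A,\eta]/z^2+e/z$. A solution is given by $\delta\eta=\int_0^z\delta e\,dz/z$ and, with $x=1/z$,
\begin{equation}\label{eta}
\eta_\al=\int_x^{x+\omega\infty}e^{\al(A)(y-x)}\,e_\al(1/y)\,\frac{dy}y,\qquad\omega=e^{\pm i(\pi/2-2\ep)}\ \text{ for }\pm\al>0 .
\end{equation}
Here $\operatorname{Re}(\al(A)\omega)<0$, and the path stays in $\Sigma_0$ with $|y|\ge c|x|$. Hence $\eta=O(z)$, and existence follows by induction. For $j=1$ replace $\omega$ by $-\overline\omega$.

If two solutions agree modulo $\m^k$, their discrepancy modulo $\m^{k+1}$ solves $z^2\eta'=[A,\eta]$. Its components are multiples of $e^{-\al(A)/z}$. A non-zero multiple cannot tend to zero on every ray of a sector of opening greater than $\pi$, so the solutions agree.
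\end{proof}

This gives two fundamental solutions of \eqref{conn},
$$\Phi=F_0\,z^\Lambda e^{-A/z},\qquad\Psi=F_1\,(-z)^\Lambda e^{-A/z}.$$
Define $b_\pm\in\Gamma$ by $\Phi=\Psi b_\pm$ on $\pm i\IR_+$. As $z\to0$ along that ray, $\Ad(e^{-A/z})b_\pm$ tends to $e^{\pm\pi i\Lambda}$. The factor $e^{-\al(A)/z}$ blows up there when $\pm\al<0$. So $\log b_\pm$ has no components along these roots, and its $\h$-component is $\pm\pi i\Lambda$. Thus
$$\nu_R(B):=(b_-,b_+,\Lambda)$$
is an $R$-valued point of $G^*$. By uniqueness, $\nu_R$ is compatible with homomorphisms of $R$ and is equivariant under $\Ad(e^h)$ for $h\in\h$.

If $\m^2=0$ then $\log F_j$ is given by \eqref{eta} with $e=B-\Lambda$. For $z\in\pm i\IR_+$ and $\pm\al>0$, the two paths pass on opposite sides of $y=0$. Taking the residue there gives
\begin{equation}\label{first}
\log b_+-\log b_-=2\pi iB\qquad(\m^2=0).
\end{equation}

{\bf Canonical Solutions.}\ \ Now let $B\in E_1$. In place of $F_j$ we will construct its action on each vector of $\g$. Fix $v\in\g_\be$, where $\be$ may be zero, and put
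$$D=\ad A-\be(A),\qquad T=\ad B-\be(\Lambda).$$
Both operators are bounded $E_1\to E_0$, and $\|T\|\le C\|B\|_1$. The section $z^{\be(\Lambda)}e^{-\be(A)/z}u(z)$ is horizontal in the adjoint representation exactly when
\begin{equation}\label{ueq}
z^2u'=(D+zT)u .
\end{equation}
The eigenvalue of $D$ on $\g_\ga$ is $\lambda_\ga=\ga(A)-\be(A)$. The kernel of $D$ is finite-dimensional, and we write $\pr$ for the projection onto it.

\begin{lem}\label{lem: formal}
Equation \eqref{ueq} has a formal solution $\sum u_k(B)z^k$ with $u_0=v$ in which each $u_k$ is a continuous polynomial map $E_1\to E_1$.
\end{lem}
\begin{proof}
First let $B\in\g$. Since $\ad A$ is invertible on the root spaces, successive gauge transformations $\exp(z^kX_k)$ make $\cA$ $\h$-valued, with polar part $\cA^0$. An $\h$-valued gauge transformation then removes the holomorphic part. So there is $\wh F\in\exp(z\g[[z]])$, with coefficients polynomial in $B$, such that $\wh F[\cA^0]=\cA$. Then $\sum u_kz^k=\Ad(\wh F)v$ solves \eqref{ueq}, that is,
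$$Du_{k+1}=(k-T)u_k .$$

We show by induction that $u_k$ extends continuously to $E_1$. The inverse of $D$ on the kernel of $\pr$ is bounded $E_0\to E_1$, so the claim for $u_{k-1}$ gives it for $(1-\pr)u_k$. No root vanishes on $A$, so $\pr T\pr=(\ad\Lambda-\be(\Lambda))\pr$. Hence for $\g_\ga\subset\ker D$ the recursion gives
$$\bigl(k-(\ga-\be)(\Lambda)\bigr)(u_k)_\ga=\bigl(T(1-\pr)u_k\bigr)_\ga .$$
The right side is a continuous polynomial on $E_1$. On $\g$ it is divisible by the non-zero affine function on the left. By density it vanishes wherever that function vanishes in $E_1$, so the quotient is a continuous polynomial on $E_1$.
\end{proof}

The next step passes to a Fuchsian system by a Borel transform. In finite dimensions this is classical; see \cite{BJL}.

\begin{prop}\label{prop: borel}
Fix $j\in\{0,1\}$ and a ray $\ell=\pm i\IR_+$. There is a sector $\Sigma\subset\Sigma_j$ of opening greater than $\pi$, containing $\ell$, with the following property. For each $\varrho>0$ there is $r>0$ such that \eqref{ueq} has a bounded holomorphic $E_1$-valued solution $u(z;B)$ on
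$$\{z\in\Sigma,\ |z|<r\}\times\{\|B\|_1<\varrho\},$$
with $u=v+O(z)$ uniformly in $B$. The solutions for different $\varrho$ agree. At infinitesimal points, $u=\Ad(F_j)v$.
\end{prop}
\begin{proof}
The series $y(\zeta)=\sum y_k\zeta^k$, with $y_k=u_k/k!$, formally solves
\begin{equation}\label{borel}
(\zeta-D)y'=Ty .
\end{equation}
Choose $r_0>0$ with $|\lambda_\ga|>2r_0$ for all non-zero $\lambda_\ga$. On $|\zeta|\le2r_0$ the operator $\zeta(\zeta-D)^{-1}$ is holomorphic and bounded $E_0\to E_1$. So \eqref{borel} reads $\zeta y'=M(\zeta)y$, where $M$ takes values in the bounded operators on $E_1$ and $\|M\|\le K$, with $K$ depending on $\varrho$.

Put $a_k=(2r_0)^k\|y_k\|_1$. Cauchy's estimates give $(k-K)a_k\le K\sum_{l<k}a_l$. For $k>2K$ the partial sums of the $a_k$ therefore grow at each step by a factor of at most $1+2K/k$. The earlier terms are bounded by Lemma \ref{lem: formal}. Hence $a_k$ grows at most polynomially, and $y$ converges for $|\zeta|<2r_0$, uniformly in $\|B\|_1<\varrho$ on smaller discs.

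Next consider the directions $\phi$ for which the half-plane $|\arg z-\phi|<\pi/2$ contains $\ell$ and lies in $\Sigma_j$. They form an interval of length $\ep$, lying within $\ep$ of the real axis. The numbers $\ga(A)$ are at an angle of more than $2\ep$ from that axis and grow like $\br\ga$. So only finitely many $\lambda_\ga$ have argument in this interval. Choose a closed subinterval $I$ of positive length containing none of these arguments. Then
$$|\zeta-\lambda_\ga|\ge c\br\ga\qquad\text{for all $\ga$, when }\arg\zeta\in I,\ |\zeta|\ge r_0 .$$
On this region $(\zeta-D)^{-1}T$ is a bounded operator on $E_1$, uniformly in $\zeta$. Thus $y$ continues holomorphically, and $\|y\|_1+\|y'\|_1\le K'e^{K'|\zeta|}$ uniformly in $\|B\|_1<\varrho$.

For $\phi\in I$ define
\begin{equation}\label{laplace}
u(z)=\frac1z\int_0^{e^{i\phi}\infty}y(\zeta)e^{-\zeta/z}d\zeta=v+\int_0^{e^{i\phi}\infty}y'(\zeta)e^{-\zeta/z}d\zeta .
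\end{equation}
Fix a small $\ep'>0$. The integrals converge for small $z$ with $|\arg z-\phi|<\pi/2-\ep'$. By Cauchy's theorem they fit together on the union $\Sigma$ of these sectors, which contains $\ell$ and has opening greater than $\pi$. The second formula shows that $u=v+O(z)$. Since $Dv=0$, \eqref{borel} transforms into \eqref{ueq}. All the limits taken are uniform in $B$, so $u$ is holomorphic in $B$.

Finally, at an infinitesimal point both $u$ and $\Ad(F_j)v$ solve \eqref{ueq} and tend to $v$ in $\Sigma$. To lowest order in $\m$ their difference has components $c_\ga e^{-\lambda_\ga/z}$, and these vanish as in Lemma \ref{lem: inf}.
\end{proof}

{\bf The Monodromy Map.}\ \ Let $v\in\g_\be$ and $w\in\g_\ga$. Along $\pm i\IR_+$, Proposition \ref{prop: borel} with $j=0$ and $j=1$ provides horizontal sections
$$\varphi_v=z^{\be(\Lambda)}e^{-\be(A)/z}(v+O(z)),\qquad\psi_w=(-z)^{\ga(\Lambda)}e^{-\ga(A)/z}(w+O(z)).$$
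By invariance of the form, the pairing
$$s_\pm(v,w):=(\varphi_v,\psi_w)\big|_{\pm i\IR_+}$$
does not depend on $z$. It is therefore an entire function of $B\in E_1$. At infinitesimal points it equals $(\Ad(\Phi)v,\Ad(\Psi)w)=(\Ad(b_\pm)v,w)$.

The map $n\mapsto\Ad(n)A$ is a bijection $N_\pm\to A+\wh{\mathfrak n}_\pm$, and each coordinate of $\log n$ is a polynomial in finitely many coordinates of $\Ad(n)A$. This follows by induction on the height, because $\al(A)\ne0$ for all roots. We may therefore make the following definition.

\begin{defn}
For $B\in E_1$, the point $\nu(B)=(b_-,b_+,\Lambda)\in G^*$ is determined by $\Lambda=\delta(B)$ and
$$(\Ad(b_\pm)A,w)=s_\pm(A,w)\qquad\text{for all }w\in\g_\ga\text{ with }\pm\ga<0 .$$
\end{defn}

\begin{prop}\label{prop: summary}
For every regular function $f$ on $G^*$, the function $f\circ\nu$ is a finite sum of entire functions on $E_1$ having weights. It agrees with $f\circ\nu_R$ at infinitesimal points. Moreover $(\Ad(b_\pm)v,w)=s_\pm(v,w)$ for all homogeneous $v,w$ and all $B\in E_1$.
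\end{prop}
\begin{proof}
Each coordinate of $\log n_\pm$ is a polynomial in finitely many $s_\pm(A,w)$. So it is entire and has the right values at infinitesimal points. By the equivariance of $\nu_R$, a coordinate on $\g_\al$ has weight $\al$. The last statement is an identity between entire functions that holds at infinitesimal points.
\end{proof}

Thus $\Ad(b_\pm)$ are the transition matrices between the two families of canonical solutions, as Stokes matrices should be.

\begin{rmk}\label{rmk: finite}
Suppose that $\g$ is reductive, and take any regular irregular type and any initial sector, as in \cite{B1,B3}. A rotation of $z$ and a choice of positive roots bring us to the setting above. The canonical solutions used in those papers are holomorphic in $B$ and have the asymptotics of Lemma \ref{lem: inf}. So their monodromy map has the same Taylor series as ours, and the two maps coincide up to the choice of $\log z$. Adding a constant to $\log z$ conjugates $b_\pm$ by some $e^{c\Lambda}$. This is a Poisson automorphism, being the flow of a multiple of $(\Lambda,\Lambda)$.
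\end{rmk}

\section{The Monodromy Map is Poisson}\label{sn: poisson}

Both sides of \eqref{goal} are now known to be entire on $E_3$, so it is enough to compare them at infinitesimal points. We adapt the contour integral of \cite[Section 4]{B1}, which is credited there to a calculation of Woodhouse. That argument works on generic symplectic leaves and uses a connection matrix at $z=\infty$. We avoid both by pulling the dressing vector fields back to $\g$.

Fix $B\in\g\otimes\m$ and put $p=\nu_R(B)$. Derivatives in a direction $\dot B\in\g\otimes R$ are computed over $R[\epsilon]/\epsilon^2$. The derivative $\dot B\mapsto Z_+-Z_-$ of $\nu_R$ is an $R$-linear endomorphism of $\g\otimes R$. By \eqref{first} it equals $2\pi i$ modulo $\m$, so it is bijective.

\begin{prop}\label{prop: key}
Let $X\in\g\otimes R$, and let $\dot B$ be the direction with $d\nu_R(\dot B)=\sigma_p(X)$. Then there is $\xi_X\in\g\otimes R$ such that:

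1) $\dot B=[\xi_X,B]$;

2) if $\wt B$ is any direction and $d\nu_R(\wt B)=(\wt Z_-,\wt Z_+)$, then
$$(X,\wt Z_+-\wt Z_-)=-2\pi i\,(\xi_X,\wt B).$$
\end{prop}
\begin{proof}
Put $U=\dot\Phi\Phi^{-1}$ on $\Sigma_0$ and $V=\dot\Psi\Psi^{-1}$ on $\Sigma_1$. Both solve
\begin{equation}\label{var}
U'-[\cA,U]=\dot B/z .
\end{equation}
By Lemma \ref{lem: inf}, as $z\to0$,
\begin{equation}\label{asymp}
U=\dot\Lambda\log z+O(z\log z),\qquad V=\dot\Lambda\log(-z)+O(z\log z).
\end{equation}
Differentiating $\Phi=\Psi b_\pm$ gives $U-V=\Ad(\Phi)Z_\pm$ on $\pm i\IR_+$, where $(Z_-,Z_+)=\sigma_p(X)$.

Let $X^\natural$ be the common value of the two sides of \eqref{dress}, and consider the horizontal sections $\varphi=\Ad(\Phi)X$ and $\psi=\Ad(\Psi)X^\natural$. On $\pm i\IR_+$ we have
$$\varphi-\psi=\Ad(\Phi)\bigl(X-\Ad(b_\pm^{-1})X^\natural\bigr)=\Ad(\Phi)Z_\pm=U-V .$$
So $U-\varphi$ and $V-\psi$ glue to a single-valued solution $\Xi=\sum\Xi_kz^k$ of \eqref{var} on $\IC^*$. The equation has a regular singularity at $\infty$, so only finitely many positive powers of $z$ occur. The coefficients satisfy
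$$(k-\ad B)\Xi_k-[A,\Xi_{k+1}]=\delta_{k0}\dot B .$$
Since $\ad B$ is nilpotent, descending induction gives $\Xi_k=0$ for $k>0$. The case $k=0$ then gives 1), with $\xi_X:=\Xi_0$.

For 2), define $\wt U,\wt V$ from $\wt B$ as $U,V$ were defined from $\dot B$. Then
$$(\varphi,\wt B)\frac{dz}z=d(\varphi,\wt U),\qquad(\psi,\wt B)\frac{dz}z=d(\psi,\wt V).$$
Cut the circle $|z|=r$ at $\pm ir$ into a right and a left arc. We get
$$2\pi i\,(\xi_X,\wt B)=\oint(\Xi,\wt B)\frac{dz}z=I_r-\Bigl[(\varphi,\wt U)-(\psi,\wt V)\Bigr]_{-ir}^{ir},$$
where $I_r$ is the integral of $(U,\wt B)\,dz/z$ over the right arc plus that of $(V,\wt B)\,dz/z$ over the left arc. Put $\kappa=(\dot\Lambda,\wt\Lambda)$. As $r\to0$, \eqref{asymp} gives
$$I_r=\kappa\bigl[(\log z)^2\bigr]_{-ir}^{ir}+o(1)=2\pi i\kappa\log r+o(1).$$
At $z=\pm ir$ we have
\begin{align*}
(\varphi,\wt U)-(\psi,\wt V)&=(\varphi,\wt U-\wt V)+(U-V,\wt V)\\
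&=(X,\wt Z_\pm)\pm\pi i\kappa\,(\log r\mp\pi i/2)+o(1).
\end{align*}
The terms in $\kappa$ cancel, and letting $r\to0$ gives 2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
By Proposition \ref{prop: summary} it remains to check \eqref{goal} at an infinitesimal point $B$. Put $X=Df(p)$ and $Y=Df'(p)$, and let $(Z_-,Z_+)=\sigma_p(X)$. By 2), the gradients of $f\circ\nu$ and $f'\circ\nu$ at $B$ are $-2\pi i\xi_X$ and $-2\pi i\xi_Y$. We now use invariance of the form, then 1) for $X$, then 2) for $Y$:
\begin{align*}
\{f\circ\nu,f'\circ\nu\}(B)&=(2\pi i)^2(B,[\xi_X,\xi_Y])=-(2\pi i)^2([\xi_X,B],\xi_Y)\\
&=2\pi i\,(Z_+-Z_-,Y)=2\pi i\,\{f,f'\}(p).\qedhere
\end{align*}
\end{proof}

\section{Ginzburg--Weinstein Isomorphisms for Loop Groups}\label{sn: GW}

In this section $\g=\mathfrak{gl}_n[w^{\pm1}]\oplus\IC\mathbf c\oplus\IC\mathbf d$, where $w=e^{i\theta}$ and $\mathbf d$ acts as $w\partial_w$. The form is $\int\tr(xy)\,d\theta/2\pi$ on loops, and $(\mathbf c,\mathbf d)=1$. We take $A=i(\mathbf d+a)$, where $a$ is a real diagonal matrix with $a_1>\dots>a_n>a_1-1$. The residue $B$ will be a smooth loop, with no $\mathbf c$ or $\mathbf d$ component. Then $b_\pm$ are formal power series in $w^{\pm1}$ with matrix coefficients.

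We embed $LK^*$ in $G^*$ by $b\mapsto(b^{-\dagger},b,\Lambda)$. Here $\dagger$ is the pointwise adjoint on the circle, and $\Lambda$ is the imaginary diagonal matrix such that $e^{\pi i\Lambda}$ is the diagonal part of $b(0)$. The Poisson bracket on $LK^*$ is defined on restrictions of regular functions, by \eqref{dress} and \eqref{bracket} for the loop algebra. As in \cite[Section 5]{B1}, $2\pi i$ times this bracket is $\pi$ times the standard real one. On $L\lk$ we use the linear bracket of the loop algebra.

On matrix-valued loops put
$$\cD=w\partial_w+\ad a,\qquad\tau_t=e^{it\cD}.$$
The operator $\cD$ is self-adjoint on $L^2$ with discrete spectrum. Its kernel is the space of constant diagonal matrices, and its positive eigenvectors are the positive root vectors. The derivation $i\cD$ commutes with $\dagger$. Any solution of $\partial_tg=i\cD g$ has eigencomponents $e^{i\lambda t}g_\lambda$, with $g_\lambda$ constant.

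We change coordinate to $t=-1/z$ and write $\Phi=p\,e^{At}$, $\Psi=q\,e^{At}$. Then $p$ and $q$ should both solve
\begin{equation}\label{pde}
\partial_tp=i\cD p-Bp/t .
\end{equation}

{\bf The Direct Problem.}

\begin{lem}\label{lem: pq}
For each smooth loop $B$, equation \eqref{pde} has solutions $p$ on $\IC\setminus[0,\infty)$ and $q$ on $\IC\setminus(-\infty,0]$, holomorphic in $t$ with values in smooth loops, with the following properties in each closed subsector.

1) $p\,(-t)^\Lambda\to1$ and $q\,t^\Lambda\to1$ in $C^\infty$ as $t\to\infty$.

2) There is $\mu$ such that every $C^k$ norm of $p$ and $q$ is $O(|t|^{-\mu})$ as $t\to0$.

3) For large $t\in\pm i\IR_+$ we have $q^{-1}p=\tau_t(b_\pm)$ and $p^{-1}q=\tau_t(b_\pm^{-1})$, as identities of Fourier series, where $\nu(B)=(b_-,b_+,\Lambda)$.
\end{lem}
\begin{proof}
The factor $F=p\,(-t)^\Lambda$ should solve \eqref{ueq} with $v=1$, $D=i\cD$ and $TF=BF-F\Lambda$. Now $T$ is bounded on each Sobolev space and $\pr T\pr=0$. So the recursion of Lemma \ref{lem: formal} has a unique solution, and its Borel transform $y$ converges near $0$ in every Sobolev norm, as in Proposition \ref{prop: borel}.

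On a closed sector avoiding the imaginary axis, $\|(\zeta-D)^{-1}\|\le K/|\zeta|$ on $L^2$. Applying $\cD^k$ to \eqref{borel} and using the Leibniz rule gives, in $L^2$ norms,
$$\|\cD^ky'\|\le\frac K{|\zeta|}\Bigl(\|T\|\,\|\cD^ky\|+C_k\sum_{l<k}\|\cD^ly\|\Bigr).$$
Fix $\mu>K\|T\|$. Gronwall's inequality and induction on $k$ give $\|\cD^ky\|=O(|\zeta|^\mu)$ for all $k$. Hence \eqref{laplace}, with $|\phi|<\pi/2$, defines $F$ on all of $|\arg z|<\pi$. It is $1+O(z)$ at $0$ and $O(|z|^\mu)$ at $\infty$. The factor $(-t)^{-\Lambda}$ only changes the value of $\mu$. This constructs $p$, and $q$ is obtained from the opposite directions $\phi$.

For large $t$ the loop $q^{-1}p$ is defined and solves $\partial_tg=i\cD g$. Its coefficients $g_\lambda$ are holomorphic in $B$. At infinitesimal points our solutions are those of Lemma \ref{lem: inf} taken modulo $\mathbf c$, by the uniqueness argument given there. So 3) holds at infinitesimal points, and hence for all $B$. The inverse is treated in the same way.
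\end{proof}

\begin{lem}\label{lem: direct}
Let $B\in L\lk$. Then $\nu(B)$ is a point $b$ of $LK^*$. The functions $p^{\pm1},q^{\pm1}$ are bounded, uniformly in $\theta$. For $\im t>0$ we have $p=q\,\tau_t(b)$, and the boundary values of $p$ satisfy $p^\dagger p=W_b$, where
$$W_b(t)=1\ \text{ for }t<0,\qquad W_b(t)=\tau_t(b^\dagger b)\ \text{ for }t>0 .$$
\end{lem}
\begin{proof}
Put $p^*(t)=p(\overline t)^\dagger$. Then $g=p^*p$ solves $\partial_tg=i\cD g$ and tends to $1$ as $t\to-\infty$. For real $t$, $\tau_t$ is an isometry of $L^2$ fixing $1$. Hence $p^*p=1$, and likewise $q^*q=1$. By Lemma \ref{lem: pq} it follows that $b_-=b_+^{-\dagger}$.

Next we have
$$\partial_t\bigl((-t)^Bp\bigr)=(-t)^B\,i\cD p .$$
Since $B$ is skew-Hermitian, the $C^k$ norms of $(-t)^{\pm B}$ are $O(|\log|t||^k)$ as $t\to0$. Suppose that 2) of Lemma \ref{lem: pq} holds with some $\mu\ge1$. Integrating along rays shows that it holds with $\mu-1/2$. So we may take $\mu<1$. The derivative above is then integrable at $0$, and $(-t)^Bp$ converges in $C^\infty$ to a unitary loop $C_0$ as $t\to0$ in closed subsectors. In the same way $t^Bq\to C_1$.

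Letting $t\to0$ along $i\IR_+$ in $q^{-1}p=\tau_t(b_+)$ gives
\begin{equation}\label{connmat}
b_+=C_1^{-1}e^{\pi iB}C_0 ,
\end{equation}
and the corresponding formula for $b_+^{-1}$. So both are smooth loops, and $b:=b_+$ lies in $LK^*$.

The behaviour at $0$ and $\infty$ shows that $p^{\pm1}$ are bounded on the left half-plane and $q^{\pm1}$ on the right half-plane. The loops $\tau_t(b^{\pm1})$ are bounded for $\im t\ge0$, because their Fourier series converge absolutely and involve only eigenvalues $\lambda\ge0$. So $p=q\,\tau_t(b)$ gives boundedness on the upper half-plane, and reflection gives it on the lower one. The formula for $p^\dagger p$ holds since $p$ is unitary for $t<0$ and $q$ is unitary for $t>0$.
\end{proof}

{\bf The Inverse Problem.}\ \ We will recover $p$ from $W_b$ by positivity. This is a familiar device in inverse scattering (compare \cite{Z}). The tool is the spectral factorisation theorem \cite{WM}:

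\smallskip
{\em Let $W$ be a measurable function on $\IR$ with values in the positive definite matrices, with $W$ and $W^{-1}$ bounded. Then $W=m^\dagger m$ almost everywhere, where $m$ and $m^{-1}$ are bounded and holomorphic on the upper half-plane. The factor $m$ is unique up to a constant unitary matrix on the left.}
\smallskip

Given $b\in LK^*$, apply this to $W=W_b$ for each $\theta$, and normalise $m$ to be positive definite at $t=i$. The maximum principle bounds $m^{\pm1}$ uniformly in $\theta$. Put $\wt m=m\,\tau_t(b)^{-1}$.

\begin{lem}\label{lem: inverse}
The functions $m$ and $\wt m$ extend holomorphically to $\IC\setminus[0,\infty)$ and $\IC\setminus(-\infty,0]$ respectively. They are bounded with bounded inverses, and smooth in $\theta$. There are $\Theta_0,\Theta_1\in L\lk$ such that both solve
$$\partial_tm=i\cD m+(\Theta_0+\Theta_1/t)\,m .$$
\end{lem}
\begin{proof}
Let $H^2$ be the matrix-valued Hardy space of the upper half-plane, and let $k(t)=1/(t+i)$ be the reproducing kernel at $i$, up to a scalar. The Toeplitz operator $T_W=T_m^*T_m$ on $H^2$ is invertible and depends smoothly on $\theta$. Since $T_m^*k=k\,m(i)$, we have
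$$T_W^{-1}k=k\,m^{-1}m(i)^{-1}.$$
Evaluating at $t=i$ shows that $m(i)$ is smooth in $\theta$. Hence $\theta\mapsto k\,m^{-1}$ is a smooth map to $H^2$. The transpose of $m^{-1}$ is the normalised factor of the transpose of $W^{-1}$, so the same is true of $\theta\mapsto k\,m$. The pointwise bound for $H^2$ functions and Cauchy's estimate now give
\begin{equation}\label{mbounds}
|\cD m|\le C|t+i|(\im t)^{-1/2},\qquad|\partial_tm|\le C/\im t .
\end{equation}

The boundary values of $m$ are unitary for $t<0$, and those of $\wt m$ are unitary for $t>0$. So both extend by the reflection $m(t)=m(\overline t)^{-\dagger}$. The extensions are holomorphic in $t$ and are smooth functions of $\theta$ with values in $L^2_{\rm loc}$, hence jointly smooth.

Put $\Theta=(\partial_tm-i\cD m)m^{-1}$. The derivation $\partial_t-i\cD$ kills $\tau_t(b)$, so $\Theta$ is also given by the same formula with $\wt m$. Therefore $\Theta$ is skew-Hermitian on both real half-axes, and extends to $\IC^*$ with $\Theta(\overline t)=-\Theta(t)^\dagger$.

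On $|t|=r$ we have $|1-t^2/r^2|=2|\im t|/r$. So by \eqref{mbounds}, on this circle $(1-t^2/r^2)\Theta$ is $O(r^{1/2})$ as $r\to\infty$ and $O(1/r)$ as $r\to0$. If $\Theta=\sum c_jt^j$, the Laurent coefficients of this product are $c_j-c_{j-2}/r^2$. Cauchy's estimates then give $c_j=0$ for $j\ge1$ (let $r\to\infty$) and for $j\le-2$ (let $r\to0$).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: GW}]
By Lemma \ref{lem: direct}, $\nu$ maps $L\lk$ into $LK^*$.

{\em Injectivity.} Suppose that $\nu(B_1)=\nu(B_2)$. Lemma \ref{lem: direct} and the uniqueness of spectral factors give $p_2=u\,p_1$, with $u$ independent of $t$. The two values of $\Lambda$ agree, so $p_2p_1^{-1}\to1$ as $t\to-\infty$. Hence $p_1=p_2$, and \eqref{pde} gives $B_1=B_2$.

{\em Surjectivity.} Given $b\in LK^*$, take $m$ and $\wt m$ as in Lemma \ref{lem: inverse}. As $t\to\infty$ along $i\IR_+$, \eqref{mbounds} gives $i\cD m+\Theta_0m=O(1/t)$, while $m^{\pm1}$ stay bounded. By the Arzel\`a--Ascoli theorem, a subsequence of these loops converges in $C^1$ to an invertible loop $u$ with
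\begin{equation}\label{gauge}
i\cD u+\Theta_0u=0 .
\end{equation}
This equation shows that $u$ is smooth and that $\cD(u^\dagger u)=0$. So $u^\dagger u$ is a constant diagonal matrix, and on replacing $u$ by $u(u^\dagger u)^{-1/2}$ we may assume that $u$ is unitary. Then $u^{-1}m$ and $u^{-1}\wt m$ solve \eqref{pde} with
$$B=-u^{-1}\Theta_1u\in L\lk .$$

Let $p,q$ be the solutions attached to this $B$. The function $p^{-1}u^{-1}m$ solves $\partial_tg=i\cD g$ and is bounded on both half-planes. So only its component with $\lambda=0$ survives, and it is a constant diagonal unitary matrix $c_0$. Likewise $q^{-1}u^{-1}\wt m=c_1$. Hence
$$\tau_t(b)=\wt m^{-1}m=c_1^{-1}\,\tau_t(\nu(B))\,c_0 .$$
Both $b$ and $\nu(B)$ have positive diagonal at $w=0$, so $c_0=c_1$. By equivariance, $b=\nu(c_0^{-1}Bc_0)$.

{\em Smoothness.} Both spaces are open subsets of Fr\'echet spaces. A map between such sets is smooth if it takes smooth curves to smooth curves \cite{KM}.

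Let $B\in L\lk$ depend smoothly on a real parameter. In the estimates of Lemmas \ref{lem: pq} and \ref{lem: direct}, derivatives in the parameter can be treated exactly like $\cD$: each satisfies the same equation, with a source made of lower derivatives. So $p$, $q$, $C_0$ and $C_1$ are smooth in the parameter, and so is $b$ by \eqref{connmat}.

Conversely, let $b$ depend smoothly on a parameter. Then so does $T_W$, and hence so do $m$, $\Theta_0$ and $\Theta_1$. The periodic solutions of the linear ordinary differential equation \eqref{gauge} are the products of $u$ with constant diagonal matrices. This space has constant dimension $n$, so locally $u$ can be chosen smoothly. Then $B$ and $c_0$ are smooth, and therefore so is $\nu^{-1}(b)=c_0^{-1}Bc_0$.

{\em Poisson structures.} Let $f,f'$ be regular functions that do not depend on the $\mathbf c$-component of $\Lambda$. Adding a multiple of $\mathbf c$ to $B$ does not change $n_\pm$. So neither $Df$ nor $\nabla(f\circ\nu)$ has a $\mathbf d$-component, and the same holds for $f'$. If $B$ is a loop then $(B,\mathbf c)=0$. Each side of \eqref{goal} therefore reduces, modulo $\mathbf c$, to the corresponding bracket for the loop algebra. Restricting this identity to $L\lk$ completes the proof.
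\end{proof}

\end{document}
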